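# Sharp rates and honest confidence intervals for instrumental-variable and proximal causal functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for linear functionals in nonparametric instrumental-variable (IV) regression and proximal causal inference, when the conditional expectation operator is unknown and may be arbitrarily ill-posed. Let γ be the smaller of the smoothness-to-dimension ratios of the structural function and its dual representer. Root-n estimation is possible if and only if γ > 1/4, and for γ < 1/4 the minimax rate is $n^{-2\gamma}$. The best previous guarantees were root-n for γ > 1/2 and $n^{-\gamma}$ below that. We also construct confidence intervals that are valid in finite samples under arbitrarily weak instruments or proxies, and whose length adapts at the optimal rate to the strength of identification. This solves, under a Sobolev bound on the structural function, a problem posed by Smucler, Robins and Rotnitzky.

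## 1. The problem and previous work

An observation $O\sim P$ contains scalars $D,Y$ and vectors $X\in[0,1]^{d_X}$ and $Z\in[0,1]^{d_Z}$, which may share coordinates. For a known linear map $h\mapsto m(O;h)$, put

$$T(h,q)=E[Dh(X)q(Z)],\qquad b(q)=E[DYq(Z)],\qquad c(h)=E\,m(O;h).$$

The target is $\theta=c(h_0)$, where $h_0$ solves $E[D(Y-h_0(X))\mid Z]=0$. Equivalently,

$$T(h_0,q)=b(q)\quad\text{for all }q\in L^2.\tag{1}$$

A *representer* is a function $q_0$ such that

$$T(h,q_0)=c(h)\quad\text{for all }h\in L^2.\tag{2}$$

If one exists, then $\theta=b(q_0)$, even when neither equation has a unique solution.

Our standing assumption, for a fixed $\Lambda\ge2$, is the following.

**(A)** $|D|,|Y|\le1$; $X$ and $Z$ each have a Lebesgue density bounded by $\Lambda$; and $E\,m(O;h)^2\le\Lambda\|h\|_2^2$ for all $h$.

There are two main examples. In both, $X=(W,L)$ and $Z=(V,L)$, where $W,V$ have positive dimension and the covariates $L$ may be absent.

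* **IV.** Here $D=1$, $W$ is a treatment, $V$ is an instrument, and $m(O;h)=\int h(w,L)\,dw$.
* **Proximal.** Here $D$ is a binary treatment, $W,V$ are proxies for a hidden confounder, and $m(O;h)=h(W,L)$. Then $h_0,q_0$ are the two bridge functions, and θ is the mean potential outcome under treatment [4, 7].

Suppose $h_0\in H^s$ and $q_0\in H^t$ (Sobolev spaces, $s,t>0$), and write

$$\alpha=s/d_X,\qquad\beta=t/d_Z,\qquad\gamma=\min(\alpha,\beta).$$

**Known rates.** Severini and Tripathi [15] showed that a representer is necessary for regular root-n estimation. Li, Miao and Tchetgen Tchetgen [9], building on Santos [14], used one to estimate a missing-data mean without identifying the underlying distribution. They assume smoothness above half the dimension.

The best bound I know that needs only smooth solutions of (1) and (2) is due to Kallus, Mao, Uehara and Zhang [7]. It is a Rademacher complexity bound. For uniformly bounded smoothness balls it gives $n^{-1/2}$ when γ > 1/2 and $n^{-\gamma}$ when γ < 1/2.

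Bennett et al. [2] prove asymptotic normality under source and closedness conditions on the operator; see also [17]. They need a critical radius that is at least as small as $o(n^{-1/4})$, which for smoothness balls again forces γ > 1/2. I know of no previous determination of the minimax rate.

**Known confidence sets.** Smucler, Robins and Rotnitzky [16] showed that Wald and score intervals are not uniformly valid under weak dependence. They constructed valid sets for binary variables and left the general case open. Graham and Rotnitzky [6] showed that some prior restriction is unavoidable: in the unrestricted model, locally honest intervals have infinite expected length at typical ill-posed laws. Identification-robust asymptotic tests [14] and honest bands for $h_0$ [1] are known. To my knowledge they give no optimal length for θ.

## 2. Results

We observe $3n$ independent copies of $O$, with $n\ge2$. Define

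$$r_n(\gamma)=\begin{cases}n^{-1/2},&\gamma>1/4,\\ n^{-1/2}(\log n)^{1/4},&\gamma=1/4,\\ n^{-2\gamma},&\gamma<1/4.\end{cases}$$

Let $\rho_n=r_n(\gamma)$, except that $\rho_n=(\log n/n)^{1/2}$ when $\alpha=\beta=1/4$. We measure the strength of identification by

$$K_n(P)=\inf_{q\in H^t}\Big\{\sup_{\|h\|_s\le1}|c(h)-T(h,q)|+\rho_n(1+\|q\|_t)\Big\}.$$

Fix $R>0$ and $\delta\in(0,1)$. In Theorems 1 and 2, constants depend only on $s,t,\Lambda,R,\delta$ and the dimensions.

**Theorem 1 (estimation and honest inference).** There are an estimator $\hat\theta$ and an interval $I$ such that, for every $n\ge 2$, every $P$ satisfying (A), and every solution $h_0$ of (1) with $\|h_0\|_s\le R$,

$$P\{c(h_0)\in I\}\ge1-\delta,\qquad \big(E|\hat\theta-c(h_0)|^2\big)^{1/2}+E|I|\le CK_n(P).$$

Coverage requires neither a representer nor identification. The limit of $K_n(P)$ is the distance in $(H^s)^*$ from $c$ to $\{T(\cdot,q):q\in H^t\}$. By Hilbert space duality, this is zero exactly when all $H^s$ solutions of (1) give the same θ. So the interval shrinks whenever θ is identified in this sense.

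Let $\mathcal P(Q)$ be the set of laws satisfying (A) for which (1) and (2) have solutions with $\|h_0\|_s\le R$ and $\|q_0\|_t\le Q$. Large $Q$ allows weak instruments or proxies. For $Q\ge1$, the choices $q=0$ and $q=q_0$ give $K_n\le C\min(1,Q\rho_n)$ on $\mathcal P(Q)$.

**Theorem 2 (lower bound).** In each of the two examples there are $n_0,Q_0$ such that, for all $n\ge n_0$ and $Q\ge Q_0$,

$$\inf_{\hat\theta}\sup_{\mathcal P(Q)}E|\hat\theta-\theta|\ge C^{-1}\min\{1,Qr_n(\gamma)\}.$$

The same bound holds for $\sup_{\mathcal P(Q)}E|I|$, for every interval $I$ with coverage at least $3/4$ on $\mathcal P(Q)$.

**Corollary.** In both examples, for fixed $Q\ge Q_0$, root-n estimation over $\mathcal P(Q)$ is possible if and only if γ > 1/4. Unless $\alpha=\beta=1/4$, the minimax risk and the minimax interval length (for $\delta\le1/4$) are of exact order $\min\{1,Qr_n(\gamma)\}$. One procedure attains this order for all $Q\ge Q_0$ at once.

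Without hidden confounding, the *average* of the two smoothness ratios only has to exceed 1/4 [13]. Here the *minimum* must exceed 1/4. A smooth bridge function cannot compensate for a rough one.

**Theorem 3 (asymptotic normality).** Let γ > 1/4. There is an estimator $\tilde\theta$ such that, for every fixed $P$ satisfying (A) at which (1) and (2) have unique solutions in $H^s$ and $H^t$,

$$\tilde\theta=\frac1{3n}\sum_{i=1}^{3n}\Psi(O_i)+o_P(n^{-1/2}),\qquad \Psi=m(O;h_0)+Dq_0(Z)\{Y-h_0(X)\}.$$

Thus $\sqrt{3n}(\tilde\theta-\theta)\Rightarrow\mathcal N(0,\operatorname{Var}\Psi)$. The variance is finite and consistently estimable.

None of these theorems assumes a source condition, a closedness condition, a bound on ill-posedness, or smoothness of any density.

**Limitations.** The procedures use $s$ and $t$, and the interval also uses $R$. The constants are conservative. At the single point $\alpha=\beta=1/4$, the upper and lower bounds differ by a factor $(\log n)^{1/4}$.

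**Method.** We use the key idea of [9]: to learn θ it suffices to solve the representer equation, and any solution will do. We solve it by one pass of averaged stochastic descent–ascent [11]. The new ingredient is to control the *Frobenius norm* of the second-moment matrix of the iterates, instead of its trace. Trace bounds need γ > 1/2, while Frobenius bounds need only γ > 1/4.

Related ideas are unbiased estimation of matrix polynomials [8], the operator Hilbert space norm [12], bias-aware intervals [5], and double cross-fitting [10]. The lower bound uses Ingster's random-sign mixtures.

## 3. Second-moment estimates

For a square-integrable random vector ξ, define

$$N(\xi)=\|E\,\xi\xi^\top\|_F^{1/2}=\sup_{\Omega\succeq0,\ \|\Omega\|_F\le1}(E\,\xi^\top\Omega\xi)^{1/2}.$$

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

**Lemma 1.**

1. $N$ is a norm. For deterministic $x$ and $B$, we have $N(x)=|x|$ and $N(B\xi)\le\|B\|N(\xi)$. Both $E[\xi\mid\mathcal F]$ and $\xi-E[\xi\mid\mathcal F]$ have norm at most $N(\xi)$.
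2. For martingale differences, $N(\sum_i\xi_i)^2\le\sum_iN(\xi_i)^2$.
3. For independent $\xi,\xi'$, we have $\|\xi^\top\xi'\|_{L^2}\le N(\xi)N(\xi')$.

*Proof.* Part 1 follows from the two formulas for $N$. For part 2, the second-moment matrices add. For part 3, apply Cauchy–Schwarz to $E(\xi^\top\xi')^2=\operatorname{tr}(E[\xi\xi^\top]E[\xi'\xi'^\top])$. ∎

**Coordinates.** Take a sufficiently regular orthonormal wavelet basis of $L^2([0,1]^{d_X})$, ordered by resolution [3]. For $j\ge0$, let $\phi_j$ be the vector of basis functions with indices in $[2^j,2^{j+1})$. Define $\psi_l$ in the same way for $Z$.

We use two standard facts. First, $|\phi_j(x)|^2\le C2^j$ and $|\psi_l(z)|^2\le C2^l$. Second, for

$$h_u=\sum_j2^{-\alpha j}u_j^\top\phi_j,\qquad q_v=\sum_l2^{-\beta l}v_l^\top\psi_l,$$

the Sobolev norms are equivalent to $|u|$ and $|v|$. We normalize so that $\|h_u\|_s=|u|$ and $\|q_v\|_t=|v|$.

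**Lemma 2.** Let the random matrix $\mathbf M$ have blocks $\mathbf M_{lj}=\omega_{jl}D\psi_l(Z)\phi_j(X)^\top$, with finitely many nonzero weights $\omega_{jl}\ge0$. Put $\Gamma_{jl}=\omega_{jl}^2\,2^{(j+l)/2}$. For random vectors $u,v$ independent of $O$,

$$N(\mathbf Mu)\le C\|\Gamma\|^{1/2}N(u),\qquad N(\mathbf M^\top v)\le C\|\Gamma\|^{1/2}N(v).$$

*Proof.* It suffices to show that, for $S,\Omega\succeq0$,

$$E\operatorname{tr}(\mathbf MS\mathbf M^\top\Omega)\le C\|\Gamma\|\,\|S\|_F\|\Omega\|_F.$$

The left side equals

$$\sum_{j,l,j',l'}\omega_{jl}\omega_{j'l'}\,E\big[D^2(\phi_j^\top S_{jj'}\phi_{j'})(X)\,(\psi_l^\top\Omega_{ll'}\psi_{l'})(Z)\big].$$

By (A) and orthonormality,

$$E(\phi_j^\top S_{jj'}\phi_{j'})^2\le C2^jE|S_{jj'}\phi_{j'}|^2\le C2^j\|S_{jj'}\|_F^2.$$

By symmetry, $2^j$ can be replaced by $2^{\min(j,j')}$. The same holds for ψ. Cauchy–Schwarz therefore bounds the sum by

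$$C\sum_{j,l,j',l'}(\Gamma_{jl}\Gamma_{j'l'})^{1/2}\,2^{-|j-j'|/4-|l-l'|/4}\,\|S_{jj'}\|_F\|\Omega_{ll'}\|_F.$$

By the arithmetic–geometric mean inequality and symmetry, we may replace $(\Gamma_{jl}\Gamma_{j'l'})^{1/2}$ by $\Gamma_{jl}$. Cauchy–Schwarz in $j'$ and in $l'$ then gives the bound $C\sum_{j,l}\Gamma_{jl}x_jy_l$, where

$$x_j^2=\sum_{j'}\|S_{jj'}\|_F^2,\qquad y_l^2=\sum_{l'}\|\Omega_{ll'}\|_F^2.$$

Since $|x|=\|S\|_F$ and $|y|=\|\Omega\|_F$, the claim follows. ∎

**Truncation.** Let $J=\lceil2\log_2n\rceil$. From now on, take

$$\omega_{jl}=2^{-\alpha j-\beta l}\,1\{j+l\le J\}.$$

Define random vectors $\mathbf c,\mathbf b$ by

$$\mathbf c_j=2^{-\alpha j}m(O;\phi_j)\,1\{j\le J\},\qquad \mathbf b_l=2^{-\beta l}DY\psi_l(Z)\,1\{l\le J\}.$$

Write $A=E\mathbf M$, $b_J=E\mathbf b$ and $c_J=E\mathbf c$.

Splitting Γ into antidiagonals gives

$$\|\Gamma\|\le\sum_{p=0}^J2^{(1/2-2\gamma)p}.\tag{3}$$

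This is $O(1)$, $O(\log n)$ or $O(n^{1-4\gamma})$ according as γ is above, equal to, or below 1/4. If one of α, β equals 1/4 and the other is larger, we instead use $\|\Gamma\|\le\|\Gamma\|_F\le C\sqrt J$. In every case, $\|\Gamma\|\le Cn\rho_n^2$.

By (A), $E\mathbf c\mathbf c^\top\preceq\Lambda\operatorname{diag}(2^{-2\alpha j}I_{2^j})_{j\le J}$. Hence $N(\mathbf c)^4\le\Lambda^2\sum_j\Gamma_{j0}^2\le\Lambda^2\|\Gamma\|^2$, and similarly for $\mathbf b$. Thus, with $\kappa=C_0\sqrt n\,\rho_n$ for a known constant $C_0$,

$$N(\mathbf b),\,N(\mathbf c)\le\kappa,\qquad N(\mathbf Mu)\le\kappa N(u),\qquad N(\mathbf M^\top v)\le\kappa N(v)\tag{4}$$

whenever $u,v$ are independent of $O$. In particular, $\|A\|\le\kappa$.

Finally, for all $u,v\in\ell^2$,

$$\begin{aligned}|v^\top Au-T(h_u,q_v)|&\le\Lambda\sum_{p>J}2^{-\gamma p}\sum_{j+l=p}|u_j||v_l|\le Cn^{-2\gamma}|u||v|,\\ |c_J^\top u-c(h_u)|&\le Cn^{-2\gamma}|u|,\qquad |b_J^\top v-b(q_v)|\le Cn^{-2\gamma}|v|.\end{aligned}\tag{5}$$

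Note that $n^{-2\gamma}\le C\rho_n$ in all cases.

## 4. Proof of Theorem 1

### 4.1 A one-pass solver

Set

$$\varepsilon=\frac{\sqrt\delta}{7000},\qquad\eta=\frac{\varepsilon}{\kappa\sqrt n},\qquad\lambda=\frac1{n\eta}=\frac{C_0\rho_n}{\varepsilon}.$$

Define the skew-symmetric matrix $\mathbf G$ by $\mathbf G(u,v)=(\mathbf M^\top v,-\mathbf Mu)$. Let $\mathbf g=(-\mathbf c,0)$ for a *dual run*, and $\mathbf g=(0,\mathbf b)$ for a *primal run*. Write $G,g$ for their means.

Starting from $\zeta_0=0$, and using a fresh observation at each step, iterate

$$\zeta_i=\zeta_{i-1}+\eta(\mathbf G_i\zeta_{i-1}+\mathbf g_i),\qquad i=1,\dots,n.$$

Write $\zeta_i=(u^{(i)},v^{(i)})$ and $\bar\zeta=(\bar u,\bar v)=n^{-1}\sum_{i=0}^{n-1}\zeta_i$. The noise terms

$$\xi_i=(\mathbf G_i-G)\zeta_{i-1}+\mathbf g_i-g$$

are martingale differences. Summing the recursion gives

$$G\bar\zeta+g=\lambda\zeta_n-\frac1n\sum_{i=1}^n\xi_i.\tag{6}$$

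**Lemma 3.** Let $k=1+\inf_\zeta\{|\zeta|+|G\zeta+g|/\lambda\}$. For all $i\le n$,

$$|E\zeta_i|\le3k,\qquad N(\zeta_i)\le6k,\qquad N(\zeta_i-E\zeta_i)\le24\varepsilon k,\qquad N(\xi_i)\le12\kappa k.$$

Moreover, $N(G\bar\zeta+g)\le8\lambda k$.

*Proof.* Put $\Phi=I+\eta G$. Skew-symmetry gives $\Phi^\top\Phi=I+\eta^2G^\top G$. Hence $\|\Phi^i\|\le(1+\varepsilon^2/n)^{n/2}\le2$ for $i\le n$. For any deterministic ζ,

$$\zeta_i-\zeta=-\Phi^i\zeta+\eta\sum_{p=1}^i\Phi^{i-p}(G\zeta+g+\xi_p).\tag{7}$$

Taking expectations and optimizing over ζ gives $|E\zeta_i|\le3(k-1)$.

Let $N_*=\max_{i\le n}N(\zeta_i)$, which is finite. By (4), $N(\xi_p)\le\kappa(2N_*+1)$. Applying Lemma 1 to (7),

$$N(\zeta_i-E\zeta_i)\le2\eta\sqrt n\,\kappa(2N_*+1)=2\varepsilon(2N_*+1).$$

Since $\varepsilon\le1/8$, we obtain $N_*\le3(k-1)+N_*/2+1/4$. Therefore $2N_*+1\le12k$, which proves the first four bounds. By (6),

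$$N(G\bar\zeta+g)\le6\lambda k+12\kappa k/\sqrt n\le8\lambda k.\qquad∎$$

### 4.2 The estimator

Split the sample into three folds of size $n$. Perform a dual run on fold 1, and let $\hat b$ be the average of $\mathbf b$ over fold 2. Define

$$\hat\theta=\hat b^\top\bar v=\frac1n\sum_{\text{fold }2}D_iY_i\,q_{\bar v}(Z_i).$$

For a dual run, $G(u,v)+g=(A^\top v-c_J,-Au)$. Taking $u=0$ is optimal in the definition of $k$, so

$$k=1+\inf_v\{|v|+|A^\top v-c_J|/\lambda\}.\tag{8}$$

By (5), $\lambda k\le CK_n(P)$.

Write $h_0=h_{u^*}$ with $|u^*|\le R$. By (1) and (5), $|b_J-Au^*|\le C\lambda$. Now decompose

$$\hat\theta-c(h_0)=(\hat b-b_J)^\top\bar v+(b_J-Au^*)^\top\bar v+(A^\top\bar v-c_J)^\top u^*+\{c_J^\top u^*-c(h_0)\}.$$

By Lemmas 1 and 3 and (5), the four terms have $L^2$ norms at most $6k\kappa/\sqrt n$, $C\lambda k$, $8\lambda kR$ and $C\lambda$. Hence, for a known constant $C_1$,

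$$\|\hat\theta-c(h_0)\|_{L^2}\le C_1\lambda k.\tag{9}$$

This proves the risk bound.

### 4.3 The interval

The only unknown on the right of (9) is $k$. We bound it from the data.

Let $\Xi=(u^{(n)},\bar v)$ come from the dual run on fold 1. Let $\Xi'$ be an independent copy computed on fold 3. Put $\mu=E\Xi$ and

$$\hat S=1+\Xi^\top\Xi',\qquad I=\Big[\hat\theta\pm C_1\lambda\sqrt{12\max(\hat S,0)/\delta}\Big].$$

Taking expectations in (6) gives $A^\top E\bar v-c_J=\lambda Eu^{(n)}$. Substituting $v=E\bar v$ in (8) yields $k\le1+|E\bar v|+|Eu^{(n)}|$. Therefore

$$E\hat S=1+|\mu|^2\ge k^2/3.$$

Lemma 3 gives $|\mu|\le5k$ and $N(\Xi-\mu)\le48\varepsilon k$. By Lemma 1,

$$\|\hat S-E\hat S\|_{L^2}\le2(5k)(48\varepsilon k)+(48\varepsilon k)^2\le768\,\varepsilon k^2.$$

Chebyshev's inequality gives $P(\hat S<k^2/6)\le(4608\,\varepsilon)^2\le\delta/2$. By (9), the event $|\hat\theta-c(h_0)|>C_1\lambda k\sqrt{2/\delta}$ also has probability at most δ/2. Outside these two events, $c(h_0)\in I$.

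Finally, $E|\hat S|\le Ck^2$, so $E|I|\le C\lambda k\le CK_n(P)$. ∎

## 5. Proof of Theorem 3

Here $P$ is fixed, κ is constant, $\lambda\asymp n^{-1/2}$, and $n^{-2\gamma}=o(\lambda)$. Embed all vectors in $\ell^2$, and write $h_0=h_{u^*}$ and $q_0=q_{v^*}$.

Put $\zeta^*=(u^*,0)$ for a primal run and $\zeta^*=(0,v^*)$ for a dual run. In either case, (5) shows that $e=G\zeta^*+g$ satisfies $|e|=o(\lambda)$. Hence $k=O(1)$.

**Step 1: $N(\bar\zeta-\zeta^*)\to0$.** For $p\le n$, let $B_p=n^{-1}\sum_{i=0}^{p-1}\Phi^i$. Then

$$\|B_p\|\le2,\qquad\|B_pG\|=\lambda\|\Phi^p-I\|\le3\lambda.$$

By (5), $G$ converges in operator norm to the skew-adjoint operator $G_\infty$ defined by the untruncated form $T$. Uniqueness of both solutions makes $G_\infty$ injective, so its range is dense.

We have $\max_p\|B_pG_\infty\|\to0$. By density, $\max_p|B_px|\to0$ for every fixed $x$. Hence $\max_p\|B_p\Pi\|\to0$, where Π is the finite-rank projection onto the blocks of index at most a fixed $J_0$.

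The matrix $(I-\Pi)\mathbf G$ involves only blocks with $j+l>J_0$. Apply Lemma 2 and the antidiagonal bound (3) to those blocks, and bound $(I-\Pi)\mathbf g$ as in (4). This gives

$$N((I-\Pi)\xi_p)\le C2^{-(\gamma-1/4)J_0}.$$

Averaging (7) gives

$$\bar\zeta-\zeta^*=-B_n\zeta^*+\eta\sum_{p=1}^{n-1}B_{n-p}(e+\xi_p).$$

Consequently, by Lemmas 1 and 3,

$$N(\bar\zeta-\zeta^*)\le|B_n\zeta^*|+2|e|/\lambda+C\max_p\|B_p\Pi\|+C2^{-(\gamma-1/4)J_0}.$$

Let $n\to\infty$ and then $J_0\to\infty$.

**Step 2: the estimator.** Take $\bar u$ from a primal run on one fold and $\bar v$ from a dual run on another. On the remaining fold, average

$$\hat\Psi(O)=\mathbf c^\top\bar u+\mathbf b^\top\bar v-\bar v^\top\mathbf M\bar u.$$

Let $\tilde\theta$ be the mean of these averages over the three cyclic assignments of the folds.

The conditional mean of $\hat\Psi$ given the two runs is

$$v^{*\top}Au^*+(c_J-A^\top v^*)^\top\bar u+(b_J-Au^*)^\top\bar v-(\bar v-v^*)^\top A(\bar u-u^*).$$

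By (5), the first term is $\theta+o(\lambda)$, and the next two are $o(\lambda)$ in $L^2$. Lemma 3 and (5) give $N(A(\bar u-u^*))=O(\lambda)$. The runs are independent, so Step 1 and Lemma 1 show that the last term is also $o(\lambda)$ in $L^2$. Thus the conditional bias is $o_P(n^{-1/2})$.

Let $\Psi_n=\mathbf c^\top u^*+\mathbf b^\top v^*-v^{*\top}\mathbf Mu^*$. Step 1, Lemma 1 and (4) give $\|\hat\Psi-\Psi_n\|_{L^2}\to0$. The estimates in (5), applied to absolute values, give $\Psi_n\to\Psi$ in $L^1$. The tail estimate used in Step 1 shows that $\Psi_n$ is Cauchy in $L^2$. Hence $\Psi\in L^2$ and $\|\hat\Psi-\Psi\|_{L^2}\to0$.

The conditionally centered fold average of $\hat\Psi-\Psi$ therefore has variance $o(1/n)$. This proves the expansion. The same $L^2$ convergence shows that the sample variance of the values $\hat\Psi(O_i)$ is consistent. ∎

## 6. Proof of Theorem 2

In this section $w,v,\ell$ denote values of $W,V,L$, and the letters $F,G,g,e,u$ are reused.

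### 6.1 Perturbations that are hard to detect

**Lemma 4.** For large $n$ there are functions $f_\sigma,f^*_\sigma$ of $(w,\ell)$, indexed by finite sign vectors σ, with the following properties.

1. Both vanish unless $w\in[1/2,1]^{d_W}$. For every ℓ, both have zero $w$-integral, and $\int f_\sigma f_\sigma^*\,dw=1$.
2. $\|f_\sigma\|_\infty\le1/10$ and $\|f^*_\sigma\|_s\le C/r_n(\alpha)$.
3. $\langle f_\sigma,f_{\sigma'}\rangle=\sum_i\sigma_i\sigma_i'x_i$, for numbers $x_i$ with $9n^2\sum_ix_i^2\le1/200$.

There are analogous functions $g_\sigma,g_\sigma^*$ of $(v,\ell)$, with $t,\beta$ in place of $s,\alpha$.

*Proof.* Write $d=d_X$. Take compactly supported, mean-zero, orthonormal wavelets $\varpi_{jk}(w)=2^{jd_W/2}\varpi(2^jw-k)$ of class $C^r$, for an integer $r>s$.

For each level $j\ge j_0$, with $j_0$ a large constant, choose $2^{d_L}$ disjoint families of these wavelets supported in $[1/2,1]^{d_W}$. Give the families a common size $n_j\asymp2^{jd_W}$, and label them by $\{0,1\}^{d_L}$.

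Let χ be smooth, supported in $(-1,1)^{d_L}$, and satisfy $\sum_{\nu\in\mathbb Z^{d_L}}\chi(\cdot-\nu)^2=1$. If $d_L=0$, take $\chi=1$. Define

$$e_{jk\nu}(w,\ell)=n_j^{-1/2}\varpi_{jk}(w)\,\chi(2^j\ell-\nu),$$

where $\nu\in\{0,\dots,2^j\}^{d_L}$ and $k$ ranges over the family labelled $\nu\bmod2$.

For each fixed ℓ, these functions are orthogonal in $w$. Indeed, two that share a wavelet have disjoint supports in ℓ. Also $\sum_{k,\nu}\int e_{jk\nu}^2\,dw=1$. At level $j$ there are $O(2^{jd})$ of them, each with squared $L^2$ norm $O(2^{-jd})$.

Put $F_j=\sum_{k,\nu}\sigma_{jk\nu}e_{jk\nu}$. The supports have bounded overlap, so $\|F_j\|_\infty\le C$ and $\|F_j\|_{C^r}\le C2^{jr}$. The J-method description of the interpolation space $H^s=(L^2,H^r)_{s/r,2}$ [18] gives, for any coefficients $y_j$,

$$\Big\|\sum_jy_jF_j\Big\|_s^2\le C\sum_j2^{2js}y_j^2.$$

Let $j_1$ be the largest integer with $2^{j_1d}\le n^2$. Take $\mathcal J=\{j_0\}$, $\{j_0,\dots,j_1\}$ or $\{j_1\}$ according as α is above, equal to, or below 1/4. For a small constant $\varepsilon_0$, put

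$$t_j=\varepsilon_0\,2^{jd/4}n^{-1/2}|\mathcal J|^{-1/4},\qquad f_\sigma=\sum_{j\in\mathcal J}t_jF_j,\qquad f_\sigma^*=\frac1{|\mathcal J|}\sum_{j\in\mathcal J}\frac{F_j}{t_j}.$$

Property 1 follows from orthogonality. With $x_{jk\nu}=t_j^2\|e_{jk\nu}\|_2^2$,

$$\|f_\sigma\|_\infty\le C\sum_jt_j\le C\varepsilon_0,\qquad \sum x_{jk\nu}^2\le C\sum_jt_j^42^{-jd}=C\varepsilon_0^4/n^2.$$

Fix $\varepsilon_0$ small enough for the stated bounds. Finally,

$$\|f_\sigma^*\|_s^2\le Cn|\mathcal J|^{-3/2}\sum_{j\in\mathcal J}2^{jd(2\alpha-1/2)}\le Cr_n(\alpha)^{-2}.\qquad∎$$

### 6.2 A family of causal models

Take $a,\tau\in\mathbb R^2$ and $\mathbb R^2$-valued functions $F(w,\ell)$ and $G(v,\ell)$. Suppose all their entries are bounded by $1/10$ in absolute value, and $\int F\,dw=\int G\,dv=0$.

Let $L$ be uniform, and let the hidden confounder $U$ be independent of $L$ and uniform on $\{\pm1\}^2$. Given $(U,L)=(u,\ell)$, draw $(W,Y^*)$ and $(D,V)$ independently, with densities

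$$p(w,y)=\tfrac12\{1+u\cdot F+y\,\tau\cdot(u-a)\},\qquad y=\pm1,$$

$$p(D=1,v)=\tfrac12\{1+u\cdot(a+G)\},\qquad p(D=0,v)=\tfrac12\{1-u\cdot a\}.$$

Set $Y=DY^*$. This is a proximal causal model with potential outcome $Y^*$ and with $P(D=1\mid U,L)\in[0.4,0.6]$. Averaging over $U$, the observed density is

$$\tfrac14\{1+F\cdot(a+G)+y\,\tau\cdot G\}\ \text{ on }D=1,\qquad \tfrac12\{1-F\cdot a\}\ \text{ on }D=0.\tag{10}$$

Suppose $\tilde h(w,\ell)$ and $\tilde q(v,\ell)$ satisfy, for every ℓ,

$$\int\tilde h\,dw=0,\qquad\int\tilde hF\,dw=\tau,\qquad\int\tilde q\,dv=0,\qquad\int\tilde qG\,dv=a.\tag{11}$$

Put $h_0=\tilde h-\tau\cdot a$ and $q_0=2(1-\tilde q)$. Both $X$ and $Z$ are uniform, and integrating (10) gives

$$E[Dh_0\mid Z]=\tfrac12\tau\cdot G=E[DY\mid Z],\qquad E[Dq_0\mid X]=1.$$

So (A), (1) and (2) hold, and $\theta=-\tau\cdot a=EY^*$.

For the IV example, use the conditional law given $D=1$. Then (A), (1) and (2) hold with the same $h_0$, the same θ, and $q_0=1-\tilde q$.

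Fix a nonzero smooth mean-zero function $f_0(w)$, supported in $[0,1/2)^{d_W}$ and bounded by $1/10$. Fix smooth, mean-zero, orthogonal functions $g_1(v),g_2(v)$ of equal nonzero norm, bounded by $1/20$. Write $f_0^*=f_0/\|f_0\|_2^2$ and $g_i^*=g_i/\|g_i\|_2^2$. Let $a_0,\tau_0>0$ be small constants.

In each of the following two cases, we define laws indexed by σ and a sign ±.

**Case 1: a rough representer.** Let $a_1=a_0\min\{1,Qr_n(\beta)\}$, and take

$$F=(f_0,0),\qquad G=(g_\sigma,0),\qquad a=(a_1,0),\qquad\tau=(\mp\tau_0,0).$$

Then (11) holds with $\tilde h=\mp\tau_0f_0^*$ and $\tilde q=a_1g_\sigma^*$. The target is

$$\theta=\pm a_0\tau_0\min\{1,Qr_n(\beta)\}.$$

On $D=1$, four times the density (10) equals

$$1+a_1f_0+g_\sigma\,(f_0\mp y\tau_0).\tag{12}$$

**Case 2: a rough structural function.** Let $r=r_n(\alpha)$ and $x=\max(1/Q,r)\le1$, and take

$$F=(f_0,f_\sigma),\qquad G=(xg_1,\ g_2\pm g_1),\qquad a=(a_0,0),\qquad\tau=\tau_0r\,(\mp1/x,\ 1).$$

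Then (11) holds with

$$\tilde h=\tau_0r\,(f_\sigma^*\mp f_0^*/x),\qquad\tilde q=(a_0/x)(g_1^*\mp g_2^*).$$

The target is

$$\theta=\pm a_0\tau_0r/x=\pm a_0\tau_0\min\{1,Qr_n(\alpha)\}.$$

Since $\tau\cdot G=\tau_0rg_2$, four times the density on $D=1$ equals

$$1+f_0\,(a_0+xg_1)+y\tau_0rg_2+f_\sigma\,(g_2\pm g_1).\tag{13}$$

In both cases, Lemma 4 gives $\|h_0\|_s\le C\tau_0$ and $\|q_0\|_t\le C+Ca_0Q$. For small $a_0,\tau_0$ and large $Q_0$, all these laws therefore belong to $\mathcal P(Q)$.

### 6.3 The two signs cannot be distinguished

Fix a case and a sign, and write $p_\sigma$ for the observed density. Let $p_0$ be the probability density obtained by deleting the last term of (12) or (13). It depends on neither σ nor the sign, and it agrees with $p_\sigma$ on $D=0$.

In Case 1, $p_0$ does not depend on $(v,\ell)$. In Case 2, it does not depend on $(w,\ell)$ in the region $w\in[1/2,1]^{d_W}$. The following integral therefore factors, in both the proximal and the IV example:

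$$\int\frac{p_\sigma p_{\sigma'}}{p_0}=1+\omega\sum_i\sigma_i\sigma_i'x_i.$$

Here $\omega\in[0,1]$ does not depend on $\sigma,\sigma'$.

Let $\mathbb P_\pm$ be the mixture of the laws $p_\sigma^{\otimes3n}$ over uniform σ. Then

$$1+\chi^2(\mathbb P_\pm,p_0^{\otimes3n})=E_{\sigma,\sigma'}\Big(1+\omega\sum_i\sigma_i\sigma_i'x_i\Big)^{3n}\le\prod_i\cosh(3nx_i)\le e^{1/400}.$$

Hence $\mathrm{TV}(\mathbb P_+,\mathbb P_-)\le1/10$.

Under $\mathbb P_\pm$ the target equals $\pm\Delta$, with Δ as computed in each case. Every estimator satisfies

$$\mathbb E_+|\hat\theta-\Delta|+\mathbb E_-|\hat\theta+\Delta|\ge2\Delta(1-1/10),$$

so its maximal risk is at least $0.9\Delta$. An interval with coverage at least $3/4$ contains both $\Delta$ and $-\Delta$ with $\mathbb P_+$-probability at least $1-\tfrac14-\tfrac14-\tfrac1{10}$. Its maximal expected length is therefore at least $0.8\Delta$.

Use Case 1 if $\gamma=\beta$, and Case 2 if $\gamma=\alpha$. ∎

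The Corollary follows by combining Theorems 1 and 2.
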